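# The longest wire in a layout of a planar graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every planar graph with $n$ vertices and maximum degree four can be laid out on the square grid, with crossings allowed, so that all wires have length $O(\sqrt{n/\log n})$. This matches a lower bound of Leighton from 1981 and improves the bound $O(\sqrt n\log n/\log\log n)$ of Bhatt and Leighton. The layouts also have optimal area.

## 1. Introduction

Thompson's grid model [T] turns the design of an integrated circuit into a question about drawing graphs. A *layout* of a graph of maximum degree four places the vertices at distinct points of $\mathbb Z^2$ and draws the edges as edge-disjoint grid paths, called *wires*. Wires may cross each other but may not run through vertices. The two basic costs of a layout are its area and the length of its longest wire, which governs the delay of the circuit.

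Leiserson [Ls] and Valiant [V] showed that planar graphs have layouts of area $O(n\log^2 n)$. Bhatt and Leighton [BL] showed that the longest wire can be kept to $O(\sqrt n\log n/\log\log n)$. These results use only the existence of square-root separators, and under that hypothesis Leighton [Le] proved them optimal. His planar examples, however, only force a wire of length of order $\sqrt{n/\log n}$. We show that this lower bound is the true order of growth.

**Theorem 1.1.** *Every planar graph with $n\ge2$ vertices and maximum degree at most four has a layout in which all wires have length $O(\sqrt{n/\log n})$. The layout lies in a square of side $O(\sqrt{n\log n})$.*

We deduce this from a statement about partitions.

**Theorem 1.2.** *Such a graph has a map $\varphi$ from its vertices to a square array of side $O(\log n)$ with the following properties. Adjacent vertices are sent to points at distance $O(1)$. Every fibre has $O(n/\log^2 n)$ vertices, and $O(\sqrt{n/\log n})$ edges leave it.*

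Each fibre must then be drawn in a square of side $O(\sqrt{n/\log n})$. The Leiserson–Valiant bound is one logarithm too weak for this, so we prove the estimate that is needed.

**Proposition 1.3.** *Such a graph has a layout in a square of side $O(\sqrt{n\log n})$.*

Both proofs use a circle packing of the graph, together with the Cauchy–Schwarz inequality comparing a sum of radii with an area. This estimate has been used for separators [MTTV, H] and for crossing numbers [HP]. For Theorem 1.2 it gives separators that are $\log n$ layers thick, so that a long connection can be spread over many edges. Spreading of this kind, over fewer layers, goes back to [BL]. For Proposition 1.3 it shows that a single packing decomposes the graph into grid-like pieces whose sizes are square-summable over all scales at once.

Section 2 collects tools, Section 3 proves the two theorems, and Section 4 proves the proposition. Section 5 records the matching lower bounds.

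## 2. Preliminaries

Throughout, $G$ is as in Theorem 1.1 and $n$ is large. We write $a\lesssim b$ for $a=O(b)$, with an absolute constant. Squares are axis-parallel. A square $Q$ has side $\ell(Q)$, area $|Q|$ and concentric dilates $kQ$. Distances between squares are measured in the sup norm.

By Koebe's theorem [K], the vertices of $G$ are represented by discs with disjoint interiors, centres $z_v$ and radii $r_v$, so that adjacent vertices have tangent discs. We identify $v$ with $z_v$ and draw each edge as a segment, made of two radii.

**Lemma 2.1.** *If the discs of a vertex set $U$ all meet a square of side $O(\ell)$, then $\sum_{v\in U}\min(r_v,\ell)\lesssim\ell\sqrt{|U|}$, and only $O(1)$ of them have $r_v\gtrsim\ell$.*

*Proof.* Each disc contains a disc of radius $\min(r_v,\ell)$ meeting the square. These are disjoint and have total area $O(\ell^2)$. Apply Cauchy–Schwarz. ∎

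### 2.1. Routings

A *routing* puts vertices at distinct grid points and edges on grid paths, using each grid edge at most ten times. To turn it into a layout, replace each grid edge by ten parallel ones and each grid point by a square of constant size. Lengths grow by a constant factor. A routing of a subdivision of a graph gives a routing of the graph. We use two standard operations.

*Insertion* [Ls]. To add an edge $uv$, insert a column just right of $u$ and a row just above $v$, stretching the wires that cross them. The new wire steps from $u$ to the column, follows it to the row, and follows the row until it can step down to $v$. Similarly, one new column leads a wire from a vertex to the top side, and a new row and column make room for a new vertex.

*Corridors.* A corridor of width $k$ is an empty strip of $k$ grid lines, called tracks. Suppose wires end at distinct points on each of its two banks. They can be joined in prescribed pairs if every cross-section separates at most $k$ pairs: colour the corresponding intervals by tracks. In a connected network of corridors where each wire has a private track, any pairing can be realized.

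The bound of ten is always respected. The first and last steps of inserted wires overlap only if they belong to the same vertex, which accounts for four uses. At most two corridors will ever overlap, which accounts for six more.

A graph *fits in* $a$ if it has a routing in every rectangle of area at least $a$ and aspect ratio at most $100$. Here a $W\times H$ rectangle provides $\lfloor W\rfloor\times\lfloor H\rfloor$ grid points. Cutting the long side, and insertion, give two rules.

**(F1)** If two graphs fit in $a_1$ and $a_2$, and $1/99\le a_1/a_2\le 99$, their disjoint union fits in $a_1+a_2$.

**(F2)** If a graph fits in $a$ and $k$ vertices and edges are added, the result fits in $(\sqrt a+10k)^2$.

**Lemma 2.2.** *A routing in a square of side $S$, possibly with some wires led to the top side, can be changed into one in a square of side $2S$ whose wires have length at most $100S$.*

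*Proof.* The total length is at most $20S^2$. While some wire is longer than $100S$, delete it and insert it again. As long as the side is at most $2S$, the new wire and the stretching add at most $50S$ to the total. So the total drops by at least $50S$, and there are fewer than $S$ steps. ∎

### 2.2. Whitney tilings

Fix a large absolute constant $L$, whose size is dictated by Lemma 4.2.

**Lemma 2.3.** *Let finitely many proper dyadic subsquares of a square be marked, and suppose they cover it. Measure distances either in the square or in the corresponding torus. There is a tiling by proper dyadic squares such that:*

*(a) every marked square is contained in a square of the tiling;*

*(b) the squares of the tiling within distance $L\ell(Q)$ of one of its squares $Q$ have side between $\ell(Q)/2$ and $2\ell(Q)$;*

*(c) each $Q$ in the tiling lies in an $O(1)$-dilate of a marked square of the tiling whose side is at least $\ell(Q)$.*

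*Proof.* Put $s(z)=\max_{X}\big(\ell(X)-\operatorname{dist}(z,X)/5L\big)$, where $X$ runs over marked squares. Take the maximal dyadic squares $Q$ with $\ell(Q)\le\max_Qs$. This gives (a). The function $s$ is $1/5L$-Lipschitz and satisfies $(1-1/5L)\ell(Q)\le s<2\ell(Q)$ on $Q$, which gives (b).

Each $Q$ is within distance $5L\ell(X)$ of a marked $X$ with $\ell(X)\ge\ell(Q)$. If $X$ is not in the tiling, repeat with the square of the tiling that contains it. Sides at least double at each repetition, so the distances sum geometrically. This gives (c). ∎

## 3. The proof of the wire length theorem

Put
$$M=\lceil\log_2n\rceil,\qquad q=\sqrt{n/M},\qquad \eta=n^{-1/3}.$$
Let $H$ be a large constant multiple of $M$. The implicit constants in Lemma 3.1 and in the counts of rows and leaves below do not depend on this multiple.

### 3.1. Thick separators

Given a vertex set $U$ and a function $\psi:U\to\{0,\dots,H\}$, let $U_0=\{\psi<H\}$ and $U_1=\{\psi>0\}$. The *band* is $U_0\cap U_1$. A *frontier vertex* is one with a neighbour in $U$ at a different level. An edge of $G[U]$ is *long* if its ends differ in level by at least two.

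**Lemma 3.1.** *Let $Y\subset U$, and let $w$ be a weight on $U$ giving no vertex more than $w(U)/1000$. There is a $\psi$ such that:*

1. *$U_0$ and $U_1$ each have between $1/100$ and $99/100$ of the weight;*
2. *the band contains at most a fraction $10H\eta$ of each of $w(U)$, $|U|$ and $|Y|$;*
3. *there are $O(H\sqrt{|U|})$ frontier vertices and $O(H/\eta)$ long edges.*

*Proof.* As in [H], take a smallest closed disc containing at least $1/100$ of the weight, and let $\rho$ be its radius. The concentric disc of radius $3\rho$ is covered by $49$ discs of radius less than $\rho$, so it contains less than half the weight.

Choose $t\in[1,2]$ uniformly. Draw the concentric circles of radii $(t+i\eta)\rho$ for $1\le i\le H$, and let $\psi(v)$ count those that have $z_v$ outside. Then (1) holds.

A vertex lies in the band with probability at most $H\eta$. The disc of $v$ meets a given circle with probability $O(\min(r_v,\rho)/\rho)$, and only if it meets the disc of radius $3\rho$. By Lemma 2.1, the expected number of frontier vertices is $O(H\sqrt{|U|})$. Markov's inequality gives a $t$ satisfying this bound and (2).

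Finally, a long edge has an end whose disc has radius at least $\eta\rho/2$ and meets the annulus spanned by the circles. Comparing areas shows that there are $O(H/\eta)$ such discs. ∎

### 3.2. Proof of Theorem 1.2

We build a binary tree of vertex sets by applying Lemma 3.1 repeatedly, starting from all of $G$. The children of $U$ are $U_0$ and $U_1$. We always take $Y$ to be the set of vertices of $U$ lying in the band of an ancestor.

**First phase.** Following the boundary-weighting idea of [F], give $v\in U$ the weight
$$w(v)=\frac Mn+\frac1{Hq}\,\#\{\text{proper ancestors of $U$ at which $v$ is a frontier vertex}\}.$$
We split $U$ as long as its weight $w$ exceeds a large constant $K_0$. A split creates new weight $O(\sqrt{|U|}/q)=O(\sqrt w)$. So the weights $w_0,w_1$ of the children lie in $[w/100,\,0.995w]$ and satisfy
$$w\le w_0+w_1\le(1+10H\eta)w+O(\sqrt w).$$
In particular the depth is $O(\log M)$, and $\sqrt{w_0}+\sqrt{w_1}\ge1.09\sqrt w$.

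For a suitable constant $C$, the sum of $w-C\sqrt w$ over the current sets therefore grows by a factor at most $1+O(H\eta)$ per level. It starts below $M$, and each final set contributes at least $K_0/200$. Hence the phase ends with $O(M)$ sets, which we call *rows*. Each row has weight at most $K_0$, and so has $O(n/M)$ vertices.

**Second phase.** Split each row further, using the counting measure, until all sets have at most $n/M^2$ vertices. By (1) and (2), each row yields $O(M)$ leaves.

Take an $N\times N$ array with $N=O(M)$. Place the leaves of the $j$-th row along row $j$ of the array, in the left-to-right order of the tree. We choose $H\ge6N$.

**The map.** Call a vertex *exceptional* if it lies in two bands or is an end of a long edge. The tree has $O(M^2)$ nodes. So $O(M^2H\eta n)$ vertices lie in bands, and the number of exceptional vertices is
$$O(M^4H^2\eta^2n+M^2H/\eta)=n^{1/3+o(1)}.$$
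Define $\varphi$ arbitrarily on these. Any other vertex $v$ is of one of two kinds. If it lies in a single leaf, let $\varphi(v)$ be the position of that leaf. Otherwise it lies in the band of exactly one node $U$, and in exactly two leaves $a$ and $b$, below $U_0$ and $U_1$ respectively. We say that $v$ has *class* $(a,b)$.

Choose a path $\gamma_{ab}$ in the array from $a$ to $b$ as follows. If both lie in one row, follow that row. If they lie in rows $j\ne j'$, follow row $j$ to column $j$, that column to row $j'$, and then row $j'$ to $b$.

Let $F_{ab}$ count the frontier vertices of $U$ of class $(a,b)$. Call a level $i\in\{2,\dots,H-1\}$ *good* for the class if it contains at most $4F_{ab}/H$ of them. At least $H/2$ levels are good. To define $\varphi(v)$, start at $a$ and take one step along $\gamma_{ab}$ for each good level $i\le\psi(v)$, stopping at $b$. Thus level $1$ is sent to $a$ and level $H-1$ to $b$.

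**Edges between fibres.** Let $uv$ be an edge with non-exceptional ends. We claim that $\varphi(u)=\varphi(v)$ unless $u$ and $v$ have the same class and consecutive levels, the larger of which is good.

Since the edge is never long, its ends descend the tree together until they reach a leaf or one of them enters a band. If both enter that band, they have the same class and their levels differ by at most one, so the claim holds. Otherwise, by symmetry, $\psi(u)=0$ and $\psi(v)=1$ at some node $U$. Then $\varphi(v)$ is the leaf $a$ of $v$ below $U_0$. Below $U_0$, either $u$ accompanies $v$ to $a$, or $u$ enters a band at the level next to the side containing $v$. In both cases $\varphi(u)=a$, which proves the claim.

Such edges therefore join equal or adjacent points of the array. The number of them leaving the fibre of a point $z$ is
$$O\Big(\sum_{(a,b):\,z\in\gamma_{ab}}F_{ab}/H\Big).$$
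A pair from the second phase occurs only if $z$ is a leaf below its node $U$. These pairs contribute $O(\sum_U\sqrt{|U|})=O(q)$, because the sizes decrease geometrically. A pair from the first phase occurs only if $a$ or $b$ lies in one of two rows determined by $z$. Its frontier vertices are counted in the weight of that row, so these pairs contribute $O(K_0q)$.

**The exceptional vertices.** Replace each coordinate $\varphi^j$ by
$$v\mapsto\min_{v'}\big(\varphi^j(v')+C\,d_G(v,v')\big),$$
which is $C$-Lipschitz. This changes $\varphi$ only within distance $N/C$ of an exceptional vertex. Choose the integer constant $C$ so that $4^{N/C}\le n^{1/10}$. Then $O(n^{0.45})$ vertices are affected, and this is $O(q)$.

Each fibre now consists of part of one leaf, some band vertices and some affected vertices. It has $O(n/M^2)$ vertices, and $O(q)$ edges leave it. ∎

### 3.3. Proof of Theorem 1.1

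By Proposition 1.3, each fibre has a routing in a square of side $O(q)$. By insertion, lead the $O(q)$ edges leaving the fibre to the top side, and then apply Lemma 2.2. Arrange the squares according to the array, separated by horizontal and vertical corridors of width $k=O(q)$.

Edges between fibres join nearby squares. We can therefore colour them with $k$ colours so that edges of the same colour are far enough apart to need no common stretch of corridor. Join the two ends of each edge along the tracks of its colour. All wires have length $O(q)$, and the whole routing has side $O(Mq)$. ∎

## 4. The proof of the area estimate

We first decompose $G$ into grid-like pieces. We then show that a piece whose contents are nearly uniform is cheap to lay out, and finally add up the costs.

### 4.1. Decomposing the graph

**Lemma 4.1.** *There is a rooted tree with $O(n)$ nodes, in which each node $Q$ has at most four children, a number $b(Q)\ge1$ and a graph $G(Q)$, with the following properties.*

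1. *The graph at the root is a subdivision of $G$. Each $G(Q)$ arises from the disjoint union of the graphs of the children by adding $O(b(Q))$ vertices and edges.*
2. *Certain disjoint subtrees, called meshes, are trees of dyadic subdivisions of a square. Their bottom nodes are called tiles. Within a mesh, $b(Q)$ is proportional to $\ell(Q)$. Above the tiles only edges are added. These join touching tiles, and $O(b(t))$ of them end in each tile $t$.*
3. *Call the nodes of a mesh other than its root and tiles ordinary, and all other nodes special. Every branch has $O(\log n)$ special nodes, and $\sum_{Q\text{ special}}b(Q)^2\lesssim n$.*

*Proof.* We construct the tree for $G[U]$ recursively. If $|U|=1$, it is a single node with $b=1$. Suppose $|U|\ge2$.

*Annuli.* Take a smallest square containing more than half of $U$, and let $s$ be its side. For $k\ge0$, choose a concentric square $S_k$ with side in $[2^ks,2^{k+1}s]$ whose boundary meets as few edges of $G[U]$ as possible. The nonempty sets among $P_0=U\cap S_0$ and $P_k=U\cap(S_k\setminus S_{k-1})$ are the *pieces* of $U$.

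The piece $P=P_k$ lies in a square of side $\ell(P)=2^{k+1}s$. Put
$$\beta(P)=1+\sum_{v\in P}\frac{\min(r_v,\ell(P))}{\ell(P)}.$$
Average over the side of $S_k$, and use Lemma 2.1 for the large discs. This shows that $\partial S_k$ meets $O(1+\sum_{|j-k|\le2}\beta(P_j))$ edges. Also, if $U$ lies in a square of side $d$, then $\sum_P\ell(P)^2\lesssim d^2$.

Split the sequence of pieces at the piece containing its median vertex. Create a node, called a *joint*, whose children are that piece and the nonempty subsequences before and after it. Treat the subsequences in the same way. Let $b$ at a joint be one plus the number of edges added there. If the median piece is $P_k$, all these edges meet $\partial S_{k-1}$ or $\partial S_k$.

*Meshes.* Each piece $P$ becomes the root of a mesh on its square, which we scale to have side $1$. Let $\lambda$ be length measure on the edges of $G[P]$, plus a mass $\min(r_v,1)$ at each $v\in P$. Its total mass is $O(\beta(P))$.

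Let $\Lambda$ be a large constant, and let $B\in[\Lambda\beta(P),2\Lambda\beta(P))$ be a power of two. Mark the dyadic squares of side $1/B$, and the larger ones with $\lambda(Q)>B|Q|$. Let the tiles be given by Lemma 2.3, and put $b(Q)=B\ell(Q)$.

The parent of a tile is unmarked, so $\lambda(7t)\lesssim B|t|$ for every tile $t$, by Lemma 2.3(b). By Lemma 2.3(c), the tiles of side greater than $1/B$ have total area $O(1/\Lambda)$.

By averaging, each tile $t$ has a concentric enlargement $t^+\subset2t$ whose boundary meets $O(b(t))$ edges. Order the tiles, and assign each vertex to the first $t$ for which $t^+$ contains it. This partitions $P$ into sets $U_t\subset2t$. If $U_t$ is nonempty, its tree is attached below $t$.

Consider an edge from $U_t$ to $U_{t'}$ with $t\ne t'$. It meets $\partial t^+$ or $\partial t'^+$. Subdivide it along a path of touching tiles from $t$ to $t'$ whose intermediate tiles meet its segment, adding one vertex in each intermediate tile. A tile $t''$ is used by $O(b(t''))$ such paths. Indeed, segments of length at least $\ell(t'')$ are counted by $\lambda(7t'')$, and shorter ones meet the boundary of one of $O(1)$ nearby enlargements. This proves (1) and (2), apart from the number of nodes.

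*Depth.* For large $\Lambda$, every $U_t$ has at most $|U|/2$ vertices. For $P_0$ this follows from the minimality of $s$, and the other pieces are themselves that small. Passing from a joint to a joint directly below it also halves the number of vertices. So every branch has $O(\log n)$ special nodes, and there are $O(n)$ pieces in all.

*The square sum.* Let $N(P)$ count the pieces of the sets $U_t$ in the mesh of $P$, together with the $U_t$ that are singletons. Then $\sum_PN(P)\lesssim n$. We divide the sum defining $\beta(P)$ into three parts.

- A tile of side $1/B$ contributes at most $\lambda(2t)\lesssim\ell(t)$. By Cauchy–Schwarz, these tiles contribute $O(\sqrt{N(P)})$ in total.
- Each piece $P'$ of a set $U_t$ has at most one vertex with $r_v>\ell(P')$. By Lemma 2.1, these vertices and the singletons contribute $O(\sqrt{N(P)})$.
- The remaining vertices contribute at most $\sum\beta(P')\ell(P')$, summed over the pieces $P'$ in the larger tiles. For these pieces, $\sum\ell(P')^2\lesssim1/\Lambda$.

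Applying Cauchy–Schwarz once more gives
$$\beta(P)^2\le\frac{O(1)}{\Lambda}\sum_{P'}\beta(P')^2+O(N(P)).$$
Fix $\Lambda$ so that the coefficient is at most $1/2$, and sum over $P$. We obtain $\sum_P\beta(P)^2\lesssim n$.

This bounds the sum of $b^2$ over joints and mesh roots. In each mesh $\sum_tb(t)^2=B^2$, so it also bounds the sum over tiles and the number of nodes. ∎

### 4.2. Laying out a nearly uniform mesh

Cutting a mesh into quarters through $J$ levels pays for the separating wires $J$ times. The next lemma pays only once, apart from a term measuring the lack of uniformity.

**Lemma 4.2.** *There are absolute constants $\varepsilon,\varepsilon_1>0$ with the following property. Let the unit square be tiled by dyadic squares $I$ of side at least $2^{-J}$, where $J\ge1$, satisfying Lemma 2.3(b) on the torus. Let $x,y>0$ and $u=x/\sqrt y$. Assume that $x\ell(I)\ge1$ for all $I$ and that $uJ\le\varepsilon_1$.*

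*Let each $I$ carry a graph $G_I$ and a number $m_I=f_I\,y|I|$, with $|f_I-1|\le3\varepsilon$. Assume that any disjoint union of graphs $G_I$ fits in the sum of their $m_I$. Let $F$ be a graph of maximum degree four obtained from $\bigsqcup G_I$ by adding edges between touching squares, $O(x\ell(I))$ of them at each $I$. Put*
$$\omega=\sum_I|I|(f_I-1)^2+\sum_{\ell(I)>2^{-J}}|I|.$$
*Then $F$ fits in $\sum_Im_I+O\big(uy(1+J^{2/3}\omega)\big)$.*

*Proof.* If some square has side greater than $4/L$, there are $O(1)$ squares and (F2) suffices. Assume otherwise. Let $f$ be the function equal to $f_I$ on $I$. After adjusting $y$, we may assume that it has mean $1$.

**Step 1: evening out the density.** We correct $f$ to first order by solving a divergence equation, as in [DM]. On the torus, let $v$ be the gradient field with $\operatorname{div}v=f-1$. Then $\|Dv\|_2^2=\|f-1\|_2^2\lesssim\omega$.

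Fix a small constant $\gamma>0$. Lipschitz truncation [AF] gives a $\gamma$-Lipschitz field $\tilde v$ such that $\tilde v=v$ and $D\tilde v=Dv$ outside a set $E$ of area $O(\|Dv\|_2^2/\gamma^2)\lesssim\omega$. The map $T=\mathrm{id}+\tilde v$ is bi-Lipschitz. It pushes $f$ forward to a density $\rho$ with $\rho\circ T=f/\det DT$.

Outside $E$ we have $\det DT=f+O(|Dv|^2)$ and $|Dv|\lesssim\gamma$. Consequently
$$\|\rho-1\|_\infty\lesssim\varepsilon+\gamma,\qquad\int|\rho-1|^{4/3}\lesssim\omega.\tag{1}$$

Let $p_I$ be the image under $T$ of the centre of $I$. Let $I^*$ be the square with centre $p_I$ and side $4\ell(I)$. Draw each added edge as a segment $p_Ip_{I'}$. The square $I^*$ contains $T(I)$ and all segments starting at $p_I$, and the squares $I^*$ have bounded overlap. This gives the following bound.

**(W)** A horizontal or vertical segment of length $w$ is crossed by $O(x(w+s))$ added edges, if $\ell(I)\le s$ for all $I^*$ that meet it.

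**Step 2: a new grid.** Translate the dyadic grid of the torus at random. Starting from the whole torus, subdivide each cell $Z$ into its quarters $Z_i$, unless it meets some $I^*$ with $\ell(I)>4\ell(Z)/L$. In that case call $Z$ *final*. By Lemma 2.3(b), a final cell meets $O(1)$ squares $I^*$. There are at most $J$ levels of non-final cells.

Let $m(Z)=\sum_{p_I\in Z}m_I$. This differs from $y\int_Z\rho$ by $O(y)$ times the total area of the $I$ for which $I^*$ meets $\partial Z$. For non-final $Z$, let $s(Z)$ be the largest $\ell(I)$ such that $I^*$ meets some $\partial Z_i$, and put
$$\Delta(Z)=\max_i\frac{|m(Z_i)-m(Z)/4|}{y|Z|}+\frac{s(Z)}{\ell(Z)}.$$
Both $\Delta(Z)$ and $|m(Z)/(y|Z|)-1|$ are $O(\varepsilon+\gamma+1/L)$. We choose $\varepsilon$, $\gamma$ and $L$ to make them as small as Step 3 requires. We claim that, in expectation,
$$\sum_Z|Z|\Delta(Z)\lesssim1+\sqrt J\,\omega^{3/4}\lesssim1+J^{2/3}\omega.\tag{2}$$
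There are three contributions.

First, let $d_j$ be the martingale differences of $\rho$. Cauchy–Schwarz, the square function inequality [B] and (1) give
$$\sum_{j\le J}\|d_j\|_1\le\sqrt J\,\Big\|\big(\textstyle\sum_j d_j^2\big)^{1/2}\Big\|_{4/3}\lesssim\sqrt J\,\omega^{3/4}.$$

Second, $I^*$ meets a grid line at scale $\ell\gtrsim\ell(I)$ with probability $O(\ell(I)/\ell)$. Summing over scales, the differences between $m(Z)/y$ and $\int_Z\rho$ contribute $O(\sum_I|I|)=O(1)$.

Third, consider the terms $|Z|s(Z)/\ell(Z)$. Those with $s(Z)=2^{-J}$ sum to $O(1)$. For the others, the same probability estimate gives
$$\mathbb E\sum_Z|Z|\Big(\frac{s(Z)}{\ell(Z)}\Big)^{4/3}\lesssim\sum_{\ell(I)>2^{-J}}|I|\sum_{\ell\gtrsim\ell(I)}\Big(\frac{\ell(I)}{\ell}\Big)^{1/3}\lesssim\omega,$$
where $\ell$ runs over dyadic scales. Since $\sum_Z|Z|\le J$, Hölder's inequality bounds their contribution by $O(J^{1/4}\omega^{3/4})$.

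Fix a translate in general position that satisfies (2). Remove the $O(x)$ added edges that cross the boundary of the top cell. By (F2), they can be restored at the end at a cost of $O(uy)$.

**Step 3: the routing.** We use large constants $C_2\ll C_3$, and choose $\varepsilon_1$ after them. Define an extra area $e(Z)$ by $e(Z)=C_3uy|Z|$ for final cells, and otherwise by
$$e(Z)=\sum_ie(Z_i)+C_3uy|Z|\Delta'(Z),\qquad\Delta'(Z)=\Delta(Z)+\frac{\sum_ie(Z_i)}{y|Z|}.$$
Since $(1+C_3u)^J\le2$, we have $e(Z)\lesssim C_3uJ\,y|Z|$, so $\Delta'$ is small as well. By (2), the top cell has $e\lesssim uy(1+J^{2/3}\omega)$. It therefore suffices to prove the following claim.

> Let $0\le\alpha\le\ln100$, and let $\Pi$ be a rectangle of aspect ratio at most $\exp\alpha$ and area $m(Z)+e(Z)+C_2uy|Z|\alpha$. Then the part of $F$ in $Z$ has a routing in $\Pi$. The wires leaving $Z$ end at distinct points of the corresponding sides of $\Pi$, each within distance $s_0\sqrt y$ of its nominal position.

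Here the part of $F$ in $Z$ consists of the $G_I$ with $p_I\in Z$ and the portions of added edges inside $Z$. The nominal position of a wire is the image of its crossing point under the affine map $Z\to\Pi$. The number $s_0$ is the largest $\ell(I)$ with $I^*$ meeting $\partial Z$.

Admissible endpoints on $\partial\Pi$ exist by (W) and Hall's theorem, since $u$ is small. Fix them. Rounding to integers moves points by $O(1)$, which is absorbed in the corridor widths below. We argue upward from the final cells, in three cases.

*The cell $Z$ is final.* Route the graphs $G_I$ in a homothetic rectangle of area $m(Z)$. There remain $O(x\ell(Z))$ portions of edges, and the spare margin has width $\gtrsim C_3x\ell(Z)$. Complete them by insertion and by private tracks along the sides of $\Pi$.

*The cell $Z$ is not final and $\alpha>\ln100-1$.* Cut across the long side of $\Pi$ into four strips, one for each $Z_i$, surrounded by corridors. The strips have nearly equal areas, so we may apply the claim to them with parameter $\alpha-1$. This frees area at least $C_2uy|Z|$, so the corridors have width $\gtrsim C_2x\ell(Z)$. By (W), every wire meeting some $\partial Z_i$ can have a private track.

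*The cell $Z$ is not final and $\alpha\le\ln100-1$.* Arrange four rectangles in the pattern of the $Z_i$, using one vertical cut and then a horizontal cut in each half. Put corridors of equal width along the cuts and along the sides of $\Pi$. Give the rectangles the areas prescribed by the claim with parameter $\alpha+C_0\Delta'(Z)$.

Their corners are within $O(d)$ of the corners of the exact quarters of $\Pi$, where $d=\sqrt y\,\ell(Z)\Delta'(Z)$. So for an absolute constant $C_0$, their aspect ratios are admissible. If $C_3\ge2C_0C_2$, the area left over gives the corridors a width comparable to $C_3ud$.

Each connection still to be made crosses a single corridor. Both of its ends lie within $O(d)$ of the affine image of the point where the edge crosses $\bigcup_i\partial Z_i$. By (W), each cross-section of a corridor separates $O(ud)$ pairs of ends. For large $C_3$ there are enough tracks. ∎

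### 4.3. Assigning areas

Return to the tree of Lemma 4.1. Let $K$ be a large constant and put $D=K^2\log n$. Until $K$ is fixed, implicit constants do not depend on it.

We define areas $A(Q)$ from the bottom up. If $Q$ has children $Q_i$, set
$$\Sigma(Q)=\sum_iA(Q_i)+\begin{cases}K^2D\,b(Q)^2&Q\text{ special},\\0&Q\text{ ordinary},\end{cases}\qquad u(Q)=\frac{b(Q)}{\sqrt{\Sigma(Q)}},\qquad R(Q)=Du(Q).$$
Let $\delta(Q)=\max_i|4A(Q_i)/\Sigma(Q)-1|$ for ordinary nodes, and $\delta(Q)=1$ for special ones. Finally, put
$$c=Ku\Big(\frac{\mathbf 1_{\delta\le1}}{1+R}+(1+R)^{2/3}\delta^2\Big),\qquad A=(1+c)\Sigma.$$
By induction, $\Sigma\ge K^2Db^2$ at every node. Hence $u\le K^{-2}$, $uR\le K^{-2}$ and $c\lesssim1/K$.

**Lemma 4.3.** *For large $K$, the area $A_0$ of the root satisfies $A_0\lesssim K^4n\log n$.*

*Proof.* We have $\sqrt{A(Q)}\le\sum_i\sqrt{A(Q_i)}+O(KDb(Q))$, so $A_0\le n^4$ for large $n$. Telescoping gives
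$$A_0=K^2D\sum_{\text{special}}b^2+\sum_Qc\Sigma.$$
The first sum is $O(K^2Dn)$.

Since $A$ is superadditive, any nonnegative numbers $h(Q)$ whose sum along each branch is $O(\log n)$ satisfy
$$\sum_Qh(Q)\Sigma(Q)\lesssim A_0\log n.\tag{3}$$

At a special node, $c\Sigma\lesssim K(\Sigma/D+Db^2)$. The first term is covered by (3), and the second by Lemma 4.1.

At an ordinary node with $R<1$, we have $c\Sigma\lesssim KR\Sigma/D$. Divide a branch into runs on which the mesh and $\lfloor\log_2\Sigma\rfloor$ are constant. There are $O(\log n)$ runs. Along a run $b$ halves at each step, so the values $R<1$ sum to $O(1)$. Thus (3) applies.

At an ordinary node with $R\ge1$,
$$c\Sigma\lesssim K\,\mathbf 1_{\delta\le1}\,\Sigma/D+KD\,b^2\delta^2R^{-1/3}.$$
If $\delta\le1$, each child has at most half the area of its parent. So (3) covers the first term.

For the second term, fix a mesh, scaled to the unit square, and let $B$ be the value of $b$ at its root. For $y_0>0$ let $\phi(y)=y/(y+y_0)$, which is increasing, concave and bounded by $1$. The mean of $A(Q_i)/|Q_i|$ over the children of an ordinary node is $\Sigma(Q)/|Q|\le A(Q)/|Q|$. Hence
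$$\phi\big(A(Q)/|Q|\big)-\tfrac14\sum_i\phi\big(A(Q_i)/|Q_i|\big)$$
is nonnegative, and it is $\gtrsim\delta(Q)^2$ when $y_0\le\Sigma(Q)/|Q|\le4y_0$. Multiplying by $|Q|$ and telescoping, we find $\sum|Q|\delta^2\lesssim1$ over the nodes in this range.

Now $R=DB/\sqrt{\Sigma/|Q|}$ and $b^2=B^2|Q|$. So $\sum b^2\delta^2\lesssim B^2$ over each dyadic range of $R$. The factor $R^{-1/3}$ makes the ranges with $R\ge1$ summable, and the sum of $B^2$ over all meshes is $O(n)$.

Altogether,
$$A_0\lesssim K^2Dn+\frac{K\log n}{D}A_0=K^2Dn+\frac{A_0}K,$$
and the lemma follows. ∎

### 4.4. Proof of Proposition 1.3

Let $C_1$ be a large constant, with $K$ much larger still. Put
$$A^-=(1+c/2)\Sigma,\qquad A^+=A^-+C_1u\Sigma.$$
At special nodes $A^+\le A$. We prove the following two statements together, by induction on the total number of nodes in the subtrees involved.

**(i)** $G(Q)$ fits in $A^-(Q)$.

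**(ii)** For any list of pairwise incomparable nodes, the disjoint union of their graphs fits in the sum of their values $A^+$.

Statement (i) at the root and Lemma 4.3 give the proposition. Call $Q$ *regular* if $\delta(Q)\le\varepsilon$. Regular nodes are ordinary, and all other nodes have $c\ge K\varepsilon^2u$.

**Lists, and nodes that are not regular.** For a single node, (ii) follows from (i). If no member of a list has more than $9/10$ of the total, split the list into two parts with ratio at most $9$ and use (F1). Otherwise let $Q$ be the dominant member, and let $p\le A^+(Q)/9$ be the total of the others.

Suppose $Q$ is not regular, and replace it in the list by its children. Each child is special or has $b(Q_i)=b(Q)/2$. So by induction the new list fits in $p+\Sigma+4C_1u\Sigma$, where $\Sigma$ and $u$ refer to $Q$. By (F2), what is added at $Q$ costs a further $O(u\Sigma)$. The total is at most $p+A^-(Q)$. Taking $p=0$, this also proves (i) for such nodes.

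Suppose $Q$ is regular. Apply (ii) to $Q_1$ together with the rest of the list, and (i) to the other three children. The four areas are comparable. By (F1) and (F2), the list fits in
$$p+\Sigma+\tfrac12C_1u\Sigma+O(u\Sigma)\le p+A^+(Q).$$

**Statement (i) for a regular node.** Scale $Q$ to the unit square. Put $x=b(Q)$, $y=\Sigma(Q)$, $u=u(Q)$ and $J=\lceil R(Q)\rceil$, so that $uJ\le2K^{-2}$. For a node $X$ of the mesh below $Q$, write
$$g(X)=\frac{A(X)}{y|X|}-1.$$
Mark the nodes of side $2^{-J}$, the tiles, and the ordinary nodes having a child with $|g|>\varepsilon$. The node $Q$ is unmarked. Apply Lemma 2.3 on the torus, and denote the resulting squares by $I$. They are nodes of the mesh.

Let $\mathcal N$ consist of all nodes between $Q$ and the squares $I$, inclusive. Proper ancestors of the $I$ in $Q$ are unmarked, so $|g|\le\varepsilon$ on $\mathcal N\setminus\{Q\}$. In particular, throughout $\mathcal N$, the quantity $u(X)$ is comparable to $u$, and $1+R(X)$ is comparable to $J$. Put
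$$\Omega=\sum_{X\in\mathcal N}|X|\delta(X)^2,\qquad\Gamma=\sum_{X\in\mathcal N}|X|c(X).$$
The definitions give
$$\Gamma\gtrsim KuJ^{2/3}\Omega,\qquad A^-(Q)-\sum_IA^-(I)\ge\tfrac14\Gamma y.\tag{4}$$

For an ordinary $X\in\mathcal N$, the mean of $g^2$ over its children is at most $g(X)^2+O(\delta(X)^2+c(X))$. At $X=Q$ the term $g(X)^2$ may be omitted. Telescoping gives
$$\sum_I|I|g(I)^2\lesssim\Omega+\Gamma.$$
Telescoping one level further shows that the squares $I$ having a child with $|g|>\varepsilon$ have total area $O(\Omega+\Gamma)$. Those that are tiles have total area at most $\Omega$. By Lemma 2.3(c), all squares $I$ of side greater than $2^{-J}$ therefore have total area $O(\Omega+\Gamma)$.

We also have
$$\Gamma\gtrsim Ku.\tag{5}$$
Indeed, if the squares of side greater than $2^{-J}$ cover at least half of $Q$, then $\Omega+\Gamma\gtrsim1$, and (5) follows from (4) and $Ku\le1$. Otherwise half of $Q$ lies below $J$ unmarked nodes of $\mathcal N$. Each of these has $\delta\le1$, and hence $c\gtrsim Ku/J$.

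Now apply Lemma 4.2 with $G_I=G(I)$ and $m_I=A^+(I)$. Its hypothesis on unions is (ii). Its hypothesis on edges follows from Lemma 4.1(2), by summing over the tiles along $\partial I$. Since $A^+(I)/A(I)=1+O(c(I)+C_1u)$, we have $|f_I-1|\le3\varepsilon$ and $\omega\lesssim\Omega+\Gamma$. Thus $G(Q)$ fits in
$$\sum_IA^-(I)+O\big(C_1u+uJ^{2/3}\Omega+uJ\,\Gamma\big)\,y.$$
By (4), (5) and $uJ\le2K^{-2}$, the error term is $O(C_1/K)\,\Gamma y$. For large $K$ this is at most $\Gamma y/4$. By (4), $G(Q)$ fits in $A^-(Q)$, and the induction is complete. ∎

## 5. Optimality of the bounds

Leighton [Le] constructed, from his tree of meshes, an infinite family of planar graphs such that every layout of an $n$-vertex member has area $\Omega(n\log n)$ and a wire of length $\Omega(\sqrt{n/\log n})$. Together with Theorem 1.1, this gives the following.

**Corollary 5.1.** *For planar graphs with $n$ vertices and maximum degree four, the bound $O(\sqrt{n/\log n})$ on the longest wire is best possible up to a constant factor. It is attained by layouts whose area bound $O(n\log n)$ is also best possible.*
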